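\documentclass[10pt]{amsart}
\usepackage{amssymb,latexsym}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\SP{\#\mathrm{P}}
\def\mate{\operatorname{mate}}
\def\done{\hfill$\square$\medskip}

\begin{document}

\title{Combinatorial Expressions for $F$-polynomials in All Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the $F$-polynomial of every cluster monomial, in every skew-symmetrizable cluster algebra and for every initial seed, as the generating function of an explicit set of paths decorated with trees. We deduce that computing a coefficient of an $F$-polynomial is a problem in $\SP$, and we show that it is $\SP$-complete.
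\end{abstract}

\subjclass[2020]{Primary 13F60.}

\maketitle

\tableofcontents

\section{Introduction and main results}
\label{sec:introduction}

For every choice of coefficients, a cluster variable is determined by its $g$-vector and its $F$-polynomial~\cite{ca4}. In the classical types with an acyclic initial seed, Yang~\cite{yang} wrote each $F$-polynomial as a sum over families of paths in a weighted directed graph. In this paper we give a manifestly positive expression that requires no hypothesis on the type or on the seed.

Let $B=(b_{ij})$ be a skew-symmetrizable $n\times n$ integer matrix. Fix a diagonal matrix $D$ with positive integer diagonal entries such that $\Omega=BD$ is skew-symmetric, and put
\[
\{\mu,\nu\}=\mu\cdot\Omega\nu .
\]
We write $\eps_1,\dots,\eps_n$ for the standard basis of $\ZZ^n$, and $\mu\parallel\nu$ if $\mu$ is a positive multiple of $\nu$. For $e\in\ZZ_{\ge0}^n$ put $|e|=\sum e_i$, $t^e=\prod t_i^{e_i}$ and $\hat t^{\,e}=t^ex^{Be}$. In the cluster algebra with initial exchange matrix $B$ and principal coefficients $t_1,\dots,t_n$, every cluster monomial has the form $x^gF_g(\hat t_1,\dots,\hat t_n)$, where $g\in\ZZ^n$ is its $g$-vector and $F_g$ is its $F$-polynomial.

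Below we define \emph{decorated $g$-paths} directly from $B$ and $g$. Each has a weight, which is a monomial $t^e$ with coefficient $1$. Our main results are the following.

\begin{thm}
\label{th:main}
For every skew-symmetrizable initial exchange matrix $B$ and every cluster monomial, with $g$-vector $g$, the polynomial $F_g(t_1,\dots,t_n)$ is the sum of the weights of all decorated $g$-paths.
\end{thm}

A standard way of making the words ``combinatorial expression'' precise is membership in $\SP$: the objects counted must have polynomial size and be recognizable in polynomial time (see~\cite{pak}). Decorated paths meet this requirement.

\begin{thm}
\label{th:complexity}
Consider the coefficient of $t^e$ in $F_g$, where $B$ and $g$ are given in binary and $e$ in unary.
\begin{enumerate}
\item There is a function of $(B,g,e)$ in $\SP$ that equals this coefficient whenever $g$ is the $g$-vector of a cluster monomial.
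\item Computing this coefficient is $\SP$-hard under Turing reductions, already for cluster variables and for quivers without multiple arrows in which every vertex is a source or a sink.
\end{enumerate}
\end{thm}

Thus no formula for these coefficients can be evaluated in polynomial time unless $\mathrm{FP}=\SP$. The vector $e$ has to be in unary for (1) to hold, because the coefficients $\binom{2N}{N}$ occur already for $n=1$.

Positivity itself is known, by Lee and Schiffler~\cite{ls} in the skew-symmetric case and by Gross, Hacking, Keel and Kontsevich~\cite{ghkk} in general. Explicit positive expressions are known for special families, among them classical types~\cite{yang,tran}, surfaces and orbifolds~\cite{msw,orb}, and rank two~\cite{llz}. The general formula of Gupta~\cite{gupta} has signs, and that of Derksen, Weyman and Zelevinsky~\cite{dwz} is in terms of Euler characteristics. The flow tree formula of Alexandrov and Pioline, proved by Arg\"uz and Bousseau~\cite{ab}, computes scattering diagrams in all ranks, but in the cluster case its terms are rational numbers of both signs.

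The closest results are those of~\cite{ghkk} and of Burcroff, Lee and Mou~\cite{blm1,blm2}. In~\cite{ghkk}, a cluster monomial is a sum over broken lines, weighted by coefficients of wall-functions that are constructed order by order. In~\cite{blm1,blm2}, the wall-functions in rank two are expressed through \emph{tight gradings}, and positivity in higher rank is deduced by an order-by-order induction. What we add is an explicit rule in all ranks, together with Theorem~\ref{th:complexity}.

Our proof starts from the broken line formula of~\cite{ghkk}. The \emph{fillings} below describe the collision of two walls. They are a nested form of tight gradings, which in turn come from the compatible pairs and gradings of~\cite{llz,rupel}. We trace walls backwards along the attractor flow, as in~\cite{ks2,ab}. The main new ingredient is the \emph{meeting rule}, in the spirit of P.~Hall's collecting process. It resolves a simultaneous collision of any number of walls, with no perturbation and no extraction of roots. The proof gives the same expression for the theta function of an arbitrary $g\in\ZZ^n$. It does not give a $q$-statistic for quantum $F$-polynomials. We now give the definitions, leaving the proofs to Section~\ref{sec:proofs}.

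\medskip
\textbf{Trees:}
We define \emph{trees} $\tau$ and their \emph{normals} $\nu_\tau\in\ZZ^n_{\ge0}$ recursively. Each index $i\in\{1,\dots,n\}$ is a tree, called a \emph{leaf}, with normal $\eps_i$. If $\sigma$ and $\rho$ are trees with $\{\nu_\sigma,\nu_\rho\}>0$, and $a,b$ are coprime positive integers, then
\[
\tau=(\sigma,\rho;a,b),\qquad \nu_\tau=a\nu_\sigma+b\nu_\rho ,
\]
is a tree with \emph{branches} $\sigma$ and $\rho$.

\medskip
\textbf{Fillings:}
A tree $\tau$ has a possibly empty set of \emph{fillings}. Each filling has a \emph{content} $e\in\ZZ^n_{\ge0}$ with $e\parallel D\nu_\tau$, and we call $|e|$ its \emph{degree}. The leaf $i$ has one filling, of content $\eps_i$.

Let $\tau=(\sigma,\rho;a,b)$. Shuffle two sequences of letters $(u_i)_{i\in\ZZ}$ and $(v_j)_{j\in\ZZ}$ into a doubly infinite word $W_{a,b}$ by the rule
\begin{equation}
\label{eq:word}
u_i\text{ precedes }v_j\quad\Longleftrightarrow\quad ai<bj\ \text{ or }\ ai=bj\le0 .
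\end{equation}
A \emph{configuration} puts a filling of $\sigma$ on each of finitely many $u$-letters, and a filling of $\rho$ on each of finitely many $v$-letters. These letters are \emph{occupied}, and the content of the configuration is the sum of their contents. An occupied letter of content $e$ has \emph{load} $-\nu_\rho\cdot Be$ if it is a $u$-letter, and $\nu_\sigma\cdot Be$ if it is a $v$-letter. These loads are positive integers. Let $p$ be the total load of the $u$-letters and $q$ that of the $v$-letters.

The \emph{shadow} of an occupied $u_i$ is the shortest interval of $W_{a,b}$ beginning with $u_i$ in which the number of $v$-letters equals the total load of the $u$-letters. The shadow of an occupied $v_j$ is the shortest interval ending with $v_j$ in which the number of $u$-letters equals the total load of the $v$-letters. A \emph{filling} of $\tau$ is a configuration such that:
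\begin{itemize}
\item[(F1)] no occupied letters $u_i$ and $v_j$ lie in each other's shadows;
\item[(F2)] every occupied $u$-letter lies in the shadow of some $v$-letter;
\item[(F3)] $aq=bp>0$.
\end{itemize}
If the content is $e=D(a'\nu_\sigma+b'\nu_\rho)$, then $(p,q)=\{\nu_\sigma,\nu_\rho\}\,(a',b')$. So (F3) says that $e\parallel D\nu_\tau$.

\begin{example}
Let $n=2$, $b_{12}=-b_{21}=2$ and $\tau=(1,2;1,1)$. All loads are $2$, and
\[
W_{1,1}=\cdots\,u_{-1}\,v_{-1}\,u_0\,v_0\,v_1\,u_1\,v_2\,u_2\,\cdots .
\]
The fillings of content $(1,1)$ occupy $\{u_{-1},v_1\}$ and $\{u_0,v_2\}$. Those of content $(2,2)$ occupy $\{u_i,u_{i+1},v_{i+3},v_{i+4}\}$ for $i=-3,-2,-1$.
\end{example}

\textbf{Admissible trees:}
We define when a tree is \emph{admissible} at a point of $\RR^n$, together with some auxiliary notions. The recursion is on the number of leaves.

Let $w\in\RR^n$, and let $\nu\in\ZZ^n_{\ge0}$ be nonzero. Relative to the pair $(w,\nu)$, a tree $\pi$ is \emph{red} if $\{\nu_\pi,\nu\}>0$, and \emph{blue} otherwise. It is \emph{old} if it is admissible at $w$. It is \emph{young} if $\pi=(\sigma,\rho;a,b)$, where $\sigma$ is red, $\rho$ is blue, each of them is old or young, and they \emph{meet} in the sense given below. The branch of a young tree $\pi$ with the same color as $\pi$ is its \emph{stem}, and the other branch is $\mate(\pi)$. The \emph{ratio} of $\pi$ is $a/b$ if $\pi$ is blue and $b/a$ if $\pi$ is red.

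The \emph{code} of an old tree $\pi$ is the one-term sequence $(\pi)$. The code of a young tree is the code of its stem followed by the pair (mate, ratio). We order the old and young trees of each color lexicographically by their codes, a proper prefix being smaller. Entries are compared as follows.
\begin{itemize}
\item Of two old trees, the smaller is the one whose normal makes the smaller angle with $\nu$. Ties are broken by the alphabetical order of the written expressions.
\item $(\pi,r)$ is smaller than $(\pi',r')$ if $\pi>\pi'$, or if $\pi=\pi'$ and $r<r'$.
\end{itemize}
A red tree $\sigma$ and a blue tree $\rho$, each old or young, \emph{meet} if the following hold:
\begin{itemize}
\item[(M1)] if $\sigma$ is young, then $\mate(\sigma)<\rho$;
\item[(M2)] if $\rho$ is young, then $\mate(\rho)<\sigma$;
\item[(M3)] if both are young, they do not have the same pair of branches.
\end{itemize}

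Finally, the leaf $i$ is \emph{admissible at $z\in\RR^n$} if $z_i=0$. A tree $\tau=(\sigma,\rho;a,b)$ is \emph{admissible at $z$} if it is young relative to $(z+\lambda\Omega\nu_\tau,\ \nu_\tau)$ for some $\lambda>0$.

By induction, the normals of old and young trees are orthogonal to $w$. So there is only one value of $\lambda$ to test, namely
\begin{equation}
\label{eq:lambda}
\lambda=-\frac{\nu_\sigma\cdot z}{b\,\{\nu_\sigma,\nu_\rho\}}\,.
\end{equation}
In particular, $(\sigma,\rho;a,b)$ satisfies $\nu_\sigma\cdot w<0$ if it is old and $\nu_\sigma\cdot w=0$ if it is young. No tree is both.

\begin{example}
Type $\mathsf{A_3}$: Let $b_{12}=b_{23}=1$, $b_{13}=0$ and $D=\mathrm{Id}$. Let $z$ have nonzero coordinates with sum $0$. Then $((1,2;1,1),3;1,1)$ is admissible at $z$ exactly when $z_2,z_3>0$, and $(1,(2,3;1,1);1,1)$ exactly when $z_1,z_2<0$.
\end{example}

\textbf{Decorated paths:}
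Fix a point $z^{(0)}\in\RR^n$ whose coordinates are positive and linearly independent over $\QQ$. For a sequence $(e^{(1)},\dots,e^{(r)})$, $r\ge0$, of nonzero vectors in $\ZZ^n_{\ge0}$, put
\[
m^{(j)}=g+B\bigl(e^{(j+1)}+\dots+e^{(r)}\bigr)\qquad(0\le j\le r).
\]
The sequence is a \emph{$g$-path} if there are $\lambda_1,\dots,\lambda_r>0$ such that the points $z^{(j)}=z^{(j-1)}+\lambda_jm^{(j-1)}$ satisfy
\begin{equation}
\label{eq:path}
D^{-1}e^{(j)}\cdot z^{(j)}=0,\qquad D^{-1}e^{(j)}\cdot m^{(j)}\ne0\qquad(1\le j\le r).
\end{equation}
Since $D^{-1}e\cdot Be=0$ for all $e$, we have $D^{-1}e^{(j)}\cdot m^{(j-1)}\ne 0$ as well, so the $\lambda_j$ are uniquely determined.

A \emph{slot} at $z^{(j)}$ is a pair $(\tau,k)$, where $\tau$ is admissible at $z^{(j)}$ and $1\le k\le|\nu_\tau\cdot m^{(j)}|$. A \emph{decoration} of the path leaves each slot $(\tau,k)$ empty or puts one filling of $\tau$ in it, in such a way that the contents at $z^{(j)}$ add up to $e^{(j)}$ for $1\le j\le r$. The \emph{weight} of the decorated path is $t^{e^{(1)}+\dots+e^{(r)}}$.

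\begin{example}
Type $\mathsf{G_2}$: Let $b_{12}=1$, $b_{21}=-3$, $D=\mathrm{diag}(1,3)$ and $z^{(0)}=(\sqrt2,1)$. Mutating at $1,2,1$ gives a cluster variable with $g=(-2,3)$. The $g$-paths that have decorations are the following.
\[
\begin{array}{c|ccccc}
\text{path}&\emptyset&(\eps_1)&(2\eps_1)&(\eps_1+\eps_2)&(k\eps_2,2\eps_1),\ k=1,2,3\\ \hline
\text{decorations}&1&2&1&3&\binom3k
\end{array}
\]
The fourth path has three slots for the tree $(1,2;3,1)$, whose only filling of content $(1,1)$ occupies $u_0$ and $v_3$. The other paths use only leaves. Hence
\[
F_g=1+2t_1+t_1^2+3t_1t_2+3t_1^2t_2+3t_1^2t_2^2+t_1^2t_2^3 .
\]
\end{example}

\section{Proofs of the main results}
\label{sec:proofs}

We first state the facts about scattering diagrams that we use. Positivity of wall-functions is not among them.

We work with formal power series in $t_1,\dots,t_n$ over the group algebra $\QQ[x^m: m\in\QQ^n]$. ``To order $N$'' means modulo terms of degree greater than $N$ in the $t_i$. For a nonzero $\nu\in\ZZ^n_{\ge0}$ and a series $f=1+\sum_{e\parallel D\nu}c_e\hat t^{\,e}$ with $c_e\in\QQ$, let $T_{\nu,f}$ be the automorphism given by
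\[
T_{\nu,f}(x^m)=x^mf^{\,\nu\cdot m},\qquad T_{\nu,f}(t_i)=t_i .
\]
For fixed $\nu$ these automorphisms form an abelian group $G_\nu$. It depends only on the direction of $\nu$, because $T_{k\nu,f}=T_{\nu,f^k}$. An element of $G_\nu$ that is trivial to order $N-1$ commutes, to order $N$, with every $G_\mu$.

A \emph{wall} is a triple $(\mathfrak d,\nu,f)$ with $\nu$ primitive, $f$ as above, and $\mathfrak d$ a rational polyhedral cone of dimension $n-1$ in $\nu^\perp$. By~\cite[Theorems~1.12 and~4.9]{ghkk}, applied to principal coefficients and projected to $\RR^n$, there is a collection of walls with the following properties.
\begin{itemize}
\item[(S1)] To each order, only finitely many walls are nontrivial. The collection contains $(\eps_i^\perp,\eps_i,1+\hat t_i)$ for each $i$, and every other wall satisfies $\Omega\nu\notin\mathfrak d$.
\item[(S2)] Associate $T_{\nu,f}$ with crossing a wall from the side $\nu>0$ to the side $\nu<0$, and its inverse with the opposite crossing. The composition along a generic path, with later crossings on the left, depends only on the endpoints.
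\item[(S3)] The cluster monomial with $g$-vector $g$ is the sum of the final monomials of all broken lines with initial monomial $x^g$ and endpoint $z^{(0)}$.
\end{itemize}
Here a \emph{broken line} is a polygonal path with finitely many segments that comes from infinity and avoids the boundaries of walls and the intersections of nonparallel walls. Each segment carries a monomial $c\,t^ex^m$ and has velocity $-m$. At a bend $z\in\nu^\perp$, with $\nu$ primitive, the monomial is multiplied by a nonconstant term of $f_z^{|\nu\cdot m|}$, where $f_z$ is the product of the functions of all walls containing $z$. For arbitrary $g$, the sum in (S3) is by definition the theta function.

We also use the ordered factorization of Kontsevich and Soibelman~\cite{ks1} (see also~\cite[Section~1]{gps}).
\begin{itemize}
\item[(S4)] If $\{\alpha,\beta\}>0$, $S\in G_\alpha$ and $T\in G_\beta$, then $ST=T\,\bigl(\prod U_{a,b}\bigr)\,S$ for some $U_{a,b}\in G_{a\alpha+b\beta}$. The product is over coprime $a,b>0$, with $a/b$ increasing from left to right.
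\end{itemize}

When $\nu$ is fixed, we call $\nu\cdot Be$ the \emph{height} of $\hat t^{\,e}$. For $e\parallel D\mu$ it has the sign of $\{\nu,\mu\}$. Thus an element of $G_\mu$ multiplies each monomial by a series whose nonconstant terms all have heights of this sign.

\medskip
\textbf{Collision of two walls:}
Let $\tau=(\sigma,\rho;a,b)$. With $\nu=\nu_\tau$, the height of a configuration is $aq-bp$. As with matching brackets, the shadows of two $u$-letters are nested or disjoint, and the union of all such shadows contains exactly $p$ of the $v$-letters. The same holds with $u,v$ interchanged and $q$ in place of $p$. For an interval $I$, let $p_I$ and $q_I$ be the total loads of its $u$-letters and $v$-letters, and put $h_I=aq_I-bp_I$.

\begin{lem}
\label{lem:shadow}
Consider a configuration satisfying {\rm(F1)}.
\begin{enumerate}
\item If $I$ is the shadow of a $v$-letter, then $h_I\ge0$. If $h_I=0$, then $I$ contains $u_0$ and $v_0$, and the number of its $v$-letters is $p_I+1$.
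\item If $I$ is the shadow of a $u$-letter, then $h_I<0$.
\end{enumerate}
\end{lem}

\begin{proof}
In both cases $I$ begins with some $u_i$ and ends with some $v_j$.

(1) Let $u_{i'}$ be the first $u$-letter after $I$, and $v_{j'}$ the first $v$-letter in $I$. Then $q_I=i'-i$. By (F1), the shadow of each occupied $u$-letter of $I$ ends before $v_j$, so $p_I\le j-j'$. Therefore
\[
h_I\ge(ai'-bj)+(bj'-ai),
\]
and both summands are nonnegative by~\eqref{eq:word}. If $h_I=0$, then $p_I=j-j'$ and both summands vanish. The rule for ties in~\eqref{eq:word} then gives $j>0$ and $i\le0$, so $I$ contains $u_0$ and $v_0$.

(2) Let $u_{i''}$ be the last $u$-letter in $I$, and $v_{j''}$ the last $v$-letter before $I$. In the same way $p_I=j-j''$ and $q_I\le i''-i$, so
\[
h_I\le(ai''-bj)+(bj''-ai).
\]
Both summands are nonpositive. If both vanished, then~\eqref{eq:word} would give $j\le0<i$. This is impossible, since $u_i$ precedes $v_j$.
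\end{proof}

In a filling, the maximal shadows of $v$-letters are disjoint and contain all occupied letters, and their heights add up to $0$. By the lemma there is only one such shadow, and the occupied letters $u_i$, $v_j$ satisfy
\begin{equation}
\label{eq:positions}
|i|\le q,\qquad |j|\le p .
\end{equation}
A filling of $(\sigma,\rho;a,b)$ of degree $N$ consists of at most $N$ fillings of smaller degree, and these determine $\sigma$, $\rho$ and $a/b=p/q$. By induction, there are only finitely many pairs consisting of a tree and a filling of it of a given degree. We may therefore put
\[
f_\tau=1+\sum_{\text{fillings of }\tau}\hat t^{\,\text{content}},\qquad T_\tau=T_{\nu_\tau,f_\tau},
\]
and to each order only finitely many $T_\tau$ are nontrivial.

The next statement is a version of the tight grading formula~\cite[Theorem~1.1]{blm2} for arbitrary normals. We give a direct proof, using the separation into shadowed and free letters that goes back to~\cite{llz}.

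\begin{prop}
\label{pr:two}
If $\sigma$ and $\rho$ are trees with $\{\nu_\sigma,\nu_\rho\}>0$, then
\[
T_\sigma T_\rho=T_\rho\,\Bigl(\prod_{a/b\text{ increasing}}T_{(\sigma,\rho;a,b)}\Bigr)\,T_\sigma .
\]
\end{prop}

\begin{proof}
Fix $\tau=(\sigma,\rho;a,b)$ and work to order $N$. By (S4) we have $T_\sigma T_\rho=U_+T_{\nu_\tau,f}U_-$, where the factors of $U_+$ involve only positive heights and those of $U_-$ only negative heights. We must show that $f=f_\tau$.

Choose large integers $K,L$ with $bL-aK=1$. The shift $u_i\mapsto u_{i+K}$, $v_j\mapsto v_{j+L}$ increases $bj-ai$ by $1$. By~\eqref{eq:word}, it preserves the relative order of $u_i$ and $v_j$ whenever $-K<i\le0$. Put $i_0=-\lfloor K/2\rfloor$, and identify the two ends of the interval of $W_{a,b}$ from $u_{i_0}$ to $u_{i_0+K}$. The resulting cyclic word has $K$ letters $u$ and $L$ letters $v$. A short arc through the gluing point is a copy of an interval of $W_{a,b}$ far from $u_0$.

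In a configuration of degree at most $N$, the total length of the shadows is bounded independently of $K$. So for large $K$, shadows are defined on the cyclic word and Lemma~\ref{lem:shadow} applies to each of them. Let $Z$ be the sum of $\hat t^{\,\text{content}}$ over the configurations on the cyclic word that satisfy (F1), including the empty one. Let $Z_u$ be the part of this sum in which every occupied $u$-letter lies in the shadow of a $v$-letter, and define $Z_v$ symmetrically. Summing the inequalities of Lemma~\ref{lem:shadow} over maximal shadows gives
\begin{equation}
\label{eq:Z}
Z_u=f_\tau+(\text{terms of positive height}),\qquad
Z_v=1+(\text{terms of negative height}).
\end{equation}

If $u_i$ lies in the shadow of $v_j$, then whether $v_j$ lies in the shadow of $u_i$ is decided by the letters from $u_i$ to $v_j$. So (F1) places no condition on the $K-q$ letters $u$ outside the shadows of the $v$-letters. Each of these may be left empty or filled arbitrarily. Hence $Z$ is obtained from $Z_u$ by multiplying each term by $f_\sigma^{K-q}$. Likewise it is obtained from $Z_v$ by multiplying each term by $f_\rho^{L-p}$.

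Choose $m\in\QQ^n$ with $\nu_\sigma\cdot m=-K$ and $\nu_\rho\cdot m=L$, so that $\nu_\tau\cdot m=1$. For a configuration of content $e$ we have $\nu_\sigma\cdot(m+Be)=q-K$ and $\nu_\rho\cdot(m+Be)=L-p$. Therefore
\[
T_\sigma^{-1}(x^mZ_u)=x^mZ=T_\rho(x^mZ_v),
\]
and so $T_{\nu_\tau,f}U_-(x^mZ_v)=U_+^{-1}(x^mZ_u)$. Divide by $x^m$ and take the terms of height zero. By~\eqref{eq:Z}, the left side gives $f$ and the right side gives $f_\tau$.
\end{proof}

\textbf{Collision of many walls:}
For $z\in\RR^n$ put $\Lambda(z)=\{\mu\in\QQ^n:\mu\cdot z=0\}$. Suppose that $\Lambda(w)$ is a plane on which $\{\,,\}$ is nonzero. The nonnegative vectors of this plane form a pointed cone, and the relation $\{\mu,\mu'\}>0$ is one of the two angular orders on its rays. Call a product of elements of groups $G_\mu$, $\mu\in\Lambda(w)$, \emph{incoming} if $\{\mu,\mu'\}\ge0$ whenever a factor from $G_\mu$ stands to the left of a factor from $G_{\mu'}$. Call it \emph{outgoing} if the opposite inequalities hold.

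\begin{prop}
\label{pr:many}
Let $w$ be as above, and let $\nu\in\Lambda(w)\cap\ZZ^n_{\ge0}$ be nonzero. Suppose that, to order $N$, the incoming product of the $T_\pi$ over all old trees $\pi$ equals an outgoing product $\prod U_\mu$ with one factor $U_\mu\in G_\mu$ for each direction. Then, to order $N$,
\[
U_\nu=\prod T_\tau ,
\]
where $\tau$ runs over the trees with $\nu_\tau\parallel\nu$ that are old or young relative to $(w,\nu)$.
\end{prop}

\begin{proof}
We consider only the finitely many trees that have a filling of degree at most $N$. The branches of such a tree have the same property. List the old red trees in decreasing order, followed by the old blue trees in increasing order. The product of the $T_\pi$ along this list is the given incoming product.

If a red tree $\sigma$ stands immediately to the left of a blue tree $\rho$, then $\{\nu_\sigma,\nu_\rho\}>0$. We \emph{exchange} them, and insert between them the trees $(\sigma,\rho;a,b)$ in order of increasing $a/b$. By Proposition~\ref{pr:two} the product is unchanged. Among the inserted trees the blue ones come first. An exchanged pair stays in its new order, so it is never exchanged again. We claim that the following hold at every stage.
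\begin{itemize}
\item[(i)] Every tree in the list is old or young. From left to right, the blue trees strictly increase and the red trees strictly decrease.
\item[(ii)] A red tree and a blue tree in the list meet if and only if the red one is to the left of the blue one or they have been exchanged.
\end{itemize}
Both hold initially. Suppose that they hold just before $\sigma$ and $\rho$ are exchanged. By (ii) these two trees meet, so the inserted trees are young.

We check (i) for blue trees; the red case is its mirror image. The inserted blue trees have stem $\rho$, mate $\sigma$ and increasing ratios. So they exceed $\rho$ and are in increasing order. Let $\rho'$ be the next blue tree to their right, if there is one. Then $\rho'>\rho$. If the code of $\rho'$ does not extend that of $\rho$, then $\rho'$ exceeds all the inserted blue trees. Otherwise its next entry is a pair $(\sigma_1,r_1)$, where $\sigma_1$ was exchanged with $\rho$ earlier. Then $\sigma_1$ is to the right of $\sigma$, so $\sigma_1<\sigma$. Thus $(\sigma,r)$ is smaller than $(\sigma_1,r_1)$ for every $r$, and again $\rho'$ exceeds the inserted blue trees.

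For (ii), only pairs involving an inserted tree need attention. If both trees are inserted, then they violate (M3), and the red one is on the right. Now let $\pi$ be an inserted blue tree, and $\sigma'$ a red tree that was already present. By (i), $\sigma'$ is to the left of $\pi$ exactly when $\sigma'>\sigma=\mate(\pi)$, which is condition (M2). When this holds, $\sigma'$ was to the left of $\rho$, so $\sigma'$ and $\rho$ meet. If $\sigma'$ is young, we get $\mate(\sigma')<\rho<\pi$, which is (M1). Condition (M3) holds because $\sigma$ and $\rho$ had not been exchanged before. The case of an inserted red tree is symmetric, and the claim is proved.

By (i) no tree is listed twice, so the process stops after finitely many exchanges. All blue trees are then to the left of all red trees. By (ii), every meeting pair in the list has been exchanged. By induction on the number of leaves, the final list consists of all old and young trees, each occurring once.

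Let $V$ and $V'$ be the products over the blue and the red part of the final list. Then $VV'=U_+U_\nu U_-$, where $U_+$ and $U_-$ collect the outgoing factors on the two sides of $U_\nu$. Hence
\[
(U_+U_\nu)^{-1}V=U_-V'^{-1}.
\]
The left side involves only nonnegative heights and the right side only negative heights, so both are the identity. Comparing the terms of height zero in $x^{-m}V(x^m)=x^{-m}U_+U_\nu(x^m)$ for all $m$ gives the result.
\end{proof}

\textbf{The wall-functions:}
Let $\nu\in\Lambda(z)\cap\ZZ^n_{\ge0}$ be nonzero. Call $(z,\nu)$ \emph{regular} if the only $\mu\in\Lambda(z)$ with $\{\mu,\nu\}=0$ are the multiples of $\nu$. Equivalently, $\Lambda(z)$ is either a line or a plane on which $\{\,,\}$ is nonzero. Let $\Phi(z,\nu)\in G_\nu$ be the product of the automorphisms of those walls in $\nu^\perp$ that contain $z+\lambda\Omega\nu$ for all small $\lambda>0$.

\begin{prop}
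\label{pr:walls}
If $(z,\nu)$ is regular, then $\Phi(z,\nu)=\prod T_\tau$, where $\tau$ runs over the trees admissible at $z$ with $\nu_\tau\parallel\nu$.
\end{prop}

\begin{proof}
Denote the right side by $\Psi(z,\nu)$. We prove $\Phi=\Psi$ to order $N$, for all regular pairs, by induction on $N$. The case $N=0$ is trivial.

Put $w_\lambda=z+\lambda\Omega\nu$. Every pair $(w_\lambda,\nu)$ is regular, since $\mu\cdot w_\lambda=\mu\cdot z$ when $\{\mu,\nu\}=0$. To order $N$, both $\Phi(w_\lambda,\nu)$ and $\Psi(w_\lambda,\nu)$ are right-continuous step functions of $\lambda\ge0$ with finitely many jumps.

A closed cone that contains $w_\lambda$ for arbitrarily large $\lambda$ contains $\Omega\nu$. So by (S1), only the walls $\eps_i^\perp$ contribute to $\Phi$ for large $\lambda$. By~\eqref{eq:lambda}, only leaves contribute to $\Psi$ for large $\lambda$. The two functions therefore agree for large $\lambda$, and it remains to compare their jumps at a point $w=w_\lambda$ with $\lambda>0$. By the definition of admissibility, the value of $\Psi$ just before $\lambda$ is $\Psi(w,\nu)Y$, where $Y$ is the product of the $T_\tau$ over the trees young relative to $(w,\nu)$ with $\nu_\tau\parallel\nu$.

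If $\Lambda(w)$ is a line, then there are no young trees, and $w$ is not on the boundary of a wall. So neither function jumps.

Suppose that $\Lambda(w)$ is a plane. The rational equations and inequalities of a wall that are tight at $w$ belong to $\Lambda(w)$. So, near $w$, each wall through $w$ is invariant under translation by $\Lambda(w)^\perp$. In the plane $\RR^n/\Lambda(w)^\perp$, a wall with normal $\mu$ becomes the ray along $\Omega\mu$, the ray along $-\Omega\mu$, or their union. The walls on the first ray have product $\Phi(w,\mu)$. Let $U_\mu$ be the product for the second ray. In particular, $U_\nu$ is the value of $\Phi$ just before $\lambda$.

There are two ways around the origin of this plane, from the region where all these normals are positive to the region where they are all negative. One crosses the rays $\Omega\mu$. When it reaches $\Omega\mu$, it has already crossed the lines $\mu'^\perp$ with $\mu'\cdot\Omega\mu<0$, that is, with $\{\mu,\mu'\}>0$. So it gives the incoming product of the $\Phi(w,\mu)$. The other way gives the outgoing product of the $U_\mu$. The two products are equal by (S2).

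Each pair $(w,\mu)$ is regular. By induction, $\Phi(w,\mu)=C_\mu\Psi(w,\mu)$ with $C_\mu\in G_\mu$ trivial to order $N-1$, and hence central to order $N$. Thus the incoming product over all old trees equals the outgoing product of the $C_\mu^{-1}U_\mu$. Proposition~\ref{pr:many} gives $C_\nu^{-1}U_\nu=\Psi(w,\nu)Y$, that is, $U_\nu=\Phi(w,\nu)Y$. So the jumps agree.
\end{proof}

\textbf{Proof of Theorem~\ref{th:main}:}
Read a broken line backwards from $z^{(0)}$, and record the exponents $e^{(1)},\dots,e^{(r)}$ of the terms chosen at its bends. This gives a $g$-path whose points $z^{(j)}$ are the bends, and the $g$-path determines the broken line.

Conversely, consider a $g$-path. We claim that no nonzero rational vector is orthogonal to both $z^{(j)}$ and $m^{(j)}$. For $j=0$ this holds by the choice of $z^{(0)}$. If it holds for $j-1$, then $\dim\Lambda(z)\le1$ for every $z\in z^{(j-1)}+\RR m^{(j-1)}$. So $\Lambda(z^{(j)})$ is spanned by $D^{-1}e^{(j)}$, and the claim for $j$ follows from~\eqref{eq:path}. Hence the polygonal path through the $z^{(j)}$, continued from $z^{(r)}$ in the direction $m^{(r)}$, avoids all boundaries of walls and all intersections of nonparallel walls. None of its segments lies in a wall.

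Let $\nu$ be the primitive vector with $D\nu\parallel e^{(j)}$, and write $z=z^{(j)}$, $m=m^{(j)}$. The pair $(z,\nu)$ is regular, and $\Phi(z,\nu)=T_{\nu,f_z}$. Every tree admissible at $z$ has its normal in $\Lambda(z)=\QQ\nu$. So Proposition~\ref{pr:walls} gives
\[
f_z^{|\nu\cdot m|}=\prod_{\tau\text{ admissible at }z}f_\tau^{|\nu_\tau\cdot m|}.
\]
The right side has one factor $f_\tau$ for each slot $(\tau,k)$. Its coefficient of $\hat t^{\,e^{(j)}}$ is therefore the number of ways to decorate the path at $z^{(j)}$.

It follows that a $g$-path comes from a broken line exactly when it has a decoration. The final monomial of that broken line is $x^g\hat t^{\,e^{(1)}+\dots+e^{(r)}}$ times the number of decorations. The theorem now follows from (S3).
\done

\textbf{Proof of Theorem~\ref{th:complexity}(1):}
Put $N=|e|$; we may assume $N\ge1$. A matrix $D$ of polynomial size is found by propagating the ratios $|b_{ij}/b_{ji}|$ along a spanning forest of the graph of $B$. We encode a decorated path by listing its vectors $e^{(j)}$, its nonempty slots, and recursively the occupied letters of each filling, all in a fixed order and with integers in binary.

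\emph{Size.} In a decorated path of weight $t^e$, the nested fillings form a forest with $N$ terminal vertices in which every other vertex has at least two children. So fewer than $2N$ fillings occur, and each tree that occurs has at most $N$ leaves. Put $C=N\max(1,\max|b_{ij}|)$. For a filling of $\tau=(\sigma,\rho;a,b)$, condition (F3) and the coprimality of $a,b$ give
\[
a\le p\le C|\nu_\rho|,\qquad b\le q\le C|\nu_\sigma| .
\]
Hence $2C|\nu_\tau|\le(2C|\nu_\sigma|)(2C|\nu_\rho|)$, and by induction $|\nu_\tau|\le(2C)^N$. Together with~\eqref{eq:positions}, this shows that all labels, loads, positions and slot numbers have polynomially many digits.

\emph{Fillings.} By~\eqref{eq:word}, the number of letters of either kind in an interval is found by integer division. An occupied $u_i$ has a later letter $v_j$ in its shadow exactly when the $u$-load exceeds the number of $v$-letters in every interval that starts at $u_i$ and ends before $v_j$. It is enough to test the intervals ending just before an occupied $u$-letter or just before $v_j$. Shadows of $v$-letters are treated symmetrically. So (F1)--(F3) can be checked in polynomial time.

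\emph{Admissibility.} To test $\tau$ at $z$, compute $\lambda$ from~\eqref{eq:lambda}, check that it is positive, and put $w=z+\lambda\Omega\nu_\tau$. Then descend from the root. A subtree $(\sigma,\rho;a,b)$ with $\nu_\sigma\cdot w=0$ has to be young, and we pass to its branches. Any other subtree reached has to be old, and we test it recursively at $w$. Each subtree is visited once. The orders relative to $(w,\nu_\tau)$ are tabulated on pairs of these subtrees by increasing size, with angles compared through their squared cosines. The colors and (M1)--(M3) can then be checked directly.

\emph{Points.} Every point used here or in~\eqref{eq:path} is obtained from $z^{(0)}$ by at most $2N$ rational linear maps of polynomial size. So each test involving a point asks for the sign of a rational linear form, of polynomial size, in the coordinates of $z^{(0)}$. We answer with the sign of its first nonzero coefficient, or with $0$ for the zero form. For a given input only finitely many forms can arise. The answers are therefore all correct for some permitted $z^{(0)}$ with rapidly decreasing coordinates.

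Thus the decorated paths of weight $t^e$ for this $z^{(0)}$ have polynomial size and are recognized in polynomial time. Theorem~\ref{th:main} completes the proof.
\done

\textbf{Proof of Theorem~\ref{th:complexity}(2):}
Counting independent sets in $3$-regular graphs is $\SP$-complete~\cite{greenhill}. Let $(V,E)$ be such a graph, with $\ell$ vertices and with $N_l$ independent sets of size $l$. Put $J=E\sqcup\{0\}$. For $k\in V$ and $i\in J$, write $k\sim i$ if $i=0$ or $k$ is an endpoint of the edge $i$. Let $B$ be indexed by $V\sqcup J$, with $b_{ki}=-b_{ik}=1$ for $k\sim i$ and all other entries zero.

Mutate at all of $V$, then at all of $J$, then at all of $V$ again, and finally at $0$. Each of the first three rounds changes the sign of the exchange matrix. Put
\[
s_i=t_i\prod_{k\sim i}t_k,\qquad P_i=\prod_{k\sim i}(1+t_k),\qquad r_k=t_k^{-1}\prod_{i\sim k}s_i .
\]
The principal coefficients at the mutated vertices are successively $t_k$, $s_i$, $r_k$ and $s_0^{-1}\prod_kr_k$, and all of these are monomials with nonnegative exponents in the variables $t$. By the recurrence~\cite[Proposition~5.1]{ca4}, the $F$-polynomials produced are successively $1+t_k$, $s_i+P_i$,
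\[
H_k=\frac{r_k+\prod_{i\sim k}(s_i+P_i)}{1+t_k},
\qquad\text{and}\qquad
F=\frac{s_0^{-1}\prod_kr_k+\prod_kH_k}{s_0+P_0}\,.
\]

For $0\le j\le\ell-1$, let $c_j$ be the coefficient in $F$ of
\[
s_0^{\,j}\prod_{i\in E}s_i=t_0^{\,j}\prod_{i\in E}t_i\prod_{k\in V}t_k^{\,j+3}.
\]
To compute it, expand $F$ as a power series in the $s_i$ whose coefficients are Laurent series in the $t_k$, $k\in V$. The term $s_0^{-1}\prod_kr_k$ contributes nothing, since it contains $s_i^2$ for each edge $i$. Expand $\prod_kH_k$ according to the set $S\subseteq V$ of factors from which $r_k$ is chosen, and put $l=|S|$. Only independent sets $S$ with $l\le j$ contribute.

For such a set, each of the $3l$ edges $i$ meeting $S$ contributes $P_i$, and each other edge contributes $2P_i$. The index $0$ contributes the coefficient of $s_0^{\,j}$ in $s_0^{\,l}(s_0+P_0)^{\ell-1-l}$, which is $\binom{\ell-1-l}{j-l}P_0^{\ell-1-j}$. Including the denominators $1+t_k$, the contribution of $S$ is
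\[
2^{|E|-3l}\binom{\ell-1-l}{j-l}\prod_{k\in S}t_k^{-1}\prod_{k\in V}(1+t_k)^{\ell+1-j}.
\]
Taking the constant term in the $t_k$, we obtain
\[
c_j=\sum_{l=0}^{j}2^{|E|-3l}\binom{\ell-1-l}{j-l}(\ell+1-j)^l\,N_l .
\]
This system is triangular with nonzero diagonal entries, and $N_\ell=0$. So $c_0,\dots,c_{\ell-1}$ determine $\sum_lN_l$ in polynomial time. The exponents queried are at most $\ell+2$, and the $g$-vector of the cluster variable is computed in polynomial time by following the four rounds of mutations. This gives the required reduction.
\done

\end{document}
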